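\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref,fullpage}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{rmk}[theo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pm}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\hE}{\mathbf{E}}
\newcommand{\hD}{\mathbf{D}}
\newcommand{\hC}{\mathbf{C}}
\renewcommand{\epsilon}{\varepsilon}

\title{Non-coexistence for Wright--Fisher SPDEs\\ with small measurable drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that two types cannot coexist in the stochastic heat equation on the line with Wright--Fisher noise of strength $\nu$, for any Borel drift satisfying $|b(u)|\le\epsilon_0\nu^2u(1-u)$. The drift may favour whichever type is rare. Either one type displaces the other at linear speed, or interfaces have tight width and move like Brownian motions. The proof also covers small symmetric finite-range perturbations of the voter model on $\Z$. In particular, parity-preserving branching annihilating random walks die out at small branching rates, as predicted by Cardy and T\"auber, and the symmetric one-dimensional Neuhauser--Pacala model has a non-coexistence phase. The method is an induction on scales, closed by compactness.
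\end{abstract}

\section{Introduction and main result}
This article concerns the long-time behaviour of
\begin{equation}\label{spde}
\partial_tu=\tfrac12\Delta u+b(u)+\sqrt{\nu u(1-u)}\,\dot W,\qquad x\in\R.
\end{equation}
Here $\nu>0$, $\dot W$ is space-time white noise, $u_0:\R\to[0,1]$ is Borel, and $b$ is a Borel function with
\begin{equation}\label{small}
|b(u)|\le\epsilon\nu^2u(1-u),\qquad u\in[0,1].
\end{equation}
Solutions are $[0,1]$-valued mild solutions, continuous for $t>0$. Koskela and Tough \cite[Theorems 1.1 and 1.3]{KT} proved that they exist and are unique in law whenever $-Cu\le b(u)\le C(1-u)$, and that their laws converge when the drifts converge pointwise with $C$ fixed.

The example to keep in mind is balancing selection,
\begin{equation}\label{cubic}
b(u)=su(1-u)(1-2u),\qquad s>0.
\end{equation}
Without noise, every solution other than $0$ and $1$ converges to $1/2$. The question is whether this coexistence of two types survives the noise.

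The \emph{active set} $A(u)$ consists of the points with no neighbourhood on which $u=0$ a.e.\ or $u=1$ a.e. We write $A_t=A(u_t)$, and call $L_t=\inf A_t$ and $R_t=\sup A_t$ the \emph{edges}. A function with bounded active set is \emph{even} if it has the same value near $-\infty$ and $+\infty$, and \emph{odd} otherwise. Let $H=\Ind_{(-\infty,0)}$. We call the drift \emph{balanced} if
\[
\E_H[L_t]\le0\le\E_H[R_t]\qquad\text{for all }t>0,
\]
where the subscript is the initial condition. If $b(1-u)=-b(u)$, as in \eqref{cubic}, then $L_t$ and $-R_t$ have the same law, and so $b$ is balanced.

\begin{theo}\label{main}
There is an absolute constant $\epsilon_0>0$ such that, if \eqref{small} holds with $\epsilon\le\epsilon_0$, then for every $u_0$ and every $a<\infty$,
\begin{equation}\label{cluster}
\lim_{t\to\infty}\Pm\big(u_t\equiv0\text{ on }[-a,a]\ \text{ or }\ u_t\equiv1\text{ on }[-a,a]\big)=1.
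\end{equation}
Hence every stationary law is a mixture of the point masses at $u\equiv0$ and $u\equiv1$. If $b$ is balanced, the following also hold.
\begin{enumerate}
\item[(i)] The convergence in \eqref{cluster} is uniform in $u_0$, and remains true for $a=a(t)=o(\sqrt t)$.
\item[(ii)] If $u_0$ is even, then almost surely $u_t$ is constant for all large $t$.
\item[(iii)] If $u_0$ is odd, then $(R_t-L_t)_{t\ge0}$ is tight. As $r\to\infty$, the process $r^{-1}(L_{r^2t},R_{r^2t})$ converges in law, locally uniformly in $t$, to $(\sigma B_t,\sigma B_t)$. Here $B$ is a standard Brownian motion and $\sigma>0$ does not depend on $u_0$.
\end{enumerate}
\end{theo}

\begin{rmk}
For \eqref{cubic} with $s\le\epsilon_0\nu^2$, part (ii) says that a type introduced in a bounded region dies out almost surely, although it is favoured when rare. Our $\epsilon_0$ comes from a compactness argument and is not explicit. We make no claim about larger $s$, or about the existence of a single critical value.
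\end{rmk}

The same proof applies on the lattice. Fix $n\ge1$ and a symmetric irreducible jump kernel $\kappa$ supported in $\{-n,\dots,n\}$. In the voter model on $\{0,1\}^\Z$, site $i$ copies site $i'$ at rate $\kappa(i'-i)$. More generally, suppose that for each $i$ the pattern $\alpha$ on $\{i-n,\dots,i+n\}$ is replaced by the pattern $\beta$ at rate $c(\alpha,\beta)\ge0$. We call this a \emph{symmetric perturbation of size $\epsilon$} if each rate is within $\epsilon$ of its value in the voter model, constant patterns are never changed, and $c$ is invariant both under reflection and under exchanging $0$ and $1$. Extend configurations to $\R$ by $u(x)=u(\lfloor x\rfloor)$, so that $A(u)=\{i:u(i-1)\ne u(i)\}$.

\begin{theo}\label{lattice}
There is $\epsilon_0(\kappa,n)>0$ such that \eqref{cluster} and (i)--(iii) hold for every symmetric perturbation of size at most $\epsilon_0$.
\end{theo}

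For the nearest-neighbour voter model, $A_t$ is a system of annihilating random walks. Changing $A(u)$ at an even number of sites amounts to changing $u$ at finitely many sites. Theorem \ref{lattice} therefore contains the following.

\begin{cor}\label{barw}
Let particles perform rate-one simple random walks on $\Z$, annihilating in pairs when they share a site. At rate $\lambda$, a particle at $i$ places a child on each site of $i+F$, where $F$ is a random subset of $\{-n,\dots,n\}$ with even cardinality and symmetric law. There is $\lambda_0(n)>0$ such that for $\lambda\le\lambda_0(n)$, every finite system with an even number of particles dies out almost surely, and the probability that the origin is occupied at time $t$ tends to $0$ uniformly in the initial state.
\end{cor}

\subsection{Background}
The neutral equation, $b=0$, is well understood through Shiga's duality with coalescing Brownian motions \cite{Shi88}. Tribe \cite{Tri} showed that its interfaces rescale to annihilating Brownian motions, and Mueller and Tribe \cite{MT} showed that their width is tight. The corresponding results for the voter model are in \cite{BMSV,CD}. For a class of continuous drifts, Mueller, Mytnik and Ryzhik \cite{MMR} proved that the right edge has a speed $V$, and identified $\lim_{\nu\to\infty}\nu V$. For \eqref{cubic} this limit is zero, which leaves open whether the interface spreads. Theorem \ref{main} shows that $V$ itself is zero for large $\nu$.

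With the drift \eqref{cubic}, the function $1-2u$ is dual to particles which split into three and annihilate in pairs. Cardy and T\"auber \cite{CT} predicted by field-theoretic methods that such parity-preserving systems die out at small branching rates in dimension one, but survive at every positive rate in dimensions two and higher. On this basis Blath, Etheridge and Meredith \cite{BEM} conjectured that interacting Wright--Fisher diffusions on $\Z$ do not coexist under weak balancing selection. They proved coexistence for strong selection. Theorem \ref{main} proves the continuous-space form of this non-coexistence statement; we do not treat their lattice diffusions.

The same question arises for the model of Neuhauser and Pacala \cite{NP}, whose long-range limits are equations of the form \eqref{spde} \cite{Kli}. In its symmetric version a site changes type at rate $f(1-f+\alpha f)$, where $f$ is the fraction of its neighbours of the other type. For $\alpha$ slightly below $1$ there is coexistence in dimensions two and higher \cite{CMP,CP}. In dimension one, coexistence is known for small $\alpha$, both for this model with range at least two \cite{NP} and for the related rebellious voter model \cite{SS08a}. Non-coexistence for $\alpha$ near $1$ is supported by simulations \cite{SS08a,SV}, and Swart \cite{Swa} showed that it would follow from a strong form of interface tightness. To our knowledge it had not been proved. Theorem \ref{lattice} applies to both models, so both have a phase transition.

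Earlier extinction results use structure which is absent here. In the model of Bramson and Gray \cite{BG}, particles have one child at a time. Parity is then not preserved, and a lone particle can disappear. Sudbury \cite{Sud} proved extinction when two children are placed on the two nearest neighbours, and Sturm and Swart \cite{SS08b} proved interface tightness for voter models with exclusion dynamics. In those models the mass of each type is conserved on average.

The reason to expect extinction is simple, and is the content of the scaling argument in \cite{CT}. A branching event turns one interface into three. All three survive to distance $r$ with probability of order $r^{-3}$. An interface has of order $r^2$ opportunities to branch while it travels that distance, so branching should be invisible on large scales. The same exponent was used in \cite{SS15} for cooperative branching. The obstacle is that the three interfaces branch as well, and may create dense regions in which this picture says nothing.

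We deal with this by proving three estimates together, by induction on the scale. They say that edges advance at most diffusively, that every configuration becomes sparse, and that bounded configurations collapse. Each is uniform in the configuration, so it can be applied again after a failure. The ratio between scales is fixed, so each step needs only convergence to annihilating Brownian motions, with no rate. This way of closing an induction is borrowed from compactness methods in regularity theory, such as \cite{AL}.

\subsection*{Proof structure}
Section \ref{sec:local} collects the properties of the models which we need. Section \ref{sec:step} proves the induction step. In Section \ref{sec:balanced} we close the induction, which proves Theorem \ref{lattice} and the balanced case of Theorem \ref{main}. Section \ref{sec:unbalanced} treats the remaining drifts.

\section{Locality and the neutral models}\label{sec:local}
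Replacing $u_t(x)$ by $u_{t/\nu^2}(x/\nu)$, we assume that $\nu=1$. On the lattice we change time so that $\sum_ii^2\kappa(i)=1$. A \emph{model of size $\epsilon\le1$} is either \eqref{spde} under \eqref{small}, or a symmetric perturbation of size $\epsilon$. We fix one of these two families, and constants may depend on $\kappa$ and $n$. The model of size $0$ is called \emph{neutral}. Put $d=1$ for the SPDE and $d=4n+4$ on the lattice. We write $P_t$ for the heat semigroup and $p_t$ for its kernel.

A configuration $u$ can be \emph{cut} at points $x_1<\dots<x_k$ outside $A(u)$. Let $c_i\in\{0,1\}$ be its value near $x_i$, and set $x_0=-\infty$ and $x_{k+1}=\infty$. The \emph{piece} $u^i$ agrees with $u$ on $(x_i,x_{i+1})$ and is extended by the constants $c_i$ and $c_{i+1}$. Thus $u=\sum_iu^i-\sum_ic_i$. Pieces $i<i'$ are \emph{in contact} if $\sup A(u^i)+d>\inf A(u^{i'})$. Constant pieces are in contact with nothing.

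\begin{lem}\label{structure}
Every model is strong Markov and invariant under reflection and translation (by integers, on the lattice). Moreover:
\begin{enumerate}
\item[(a)] If $R_0\le x$, then $R_\chi\le x+d$ at $\chi=\inf\{t:R_t>x\}$. For each $T$, every moment of $\sup_{t\le T}(R_t-x)_+$ is bounded uniformly in the model and in $u_0$.
\item[(b)] If the pieces of $u_0$ evolve independently, then up to the first contact $\sum_iu^i_t-\sum_ic_i$ has the law of the process started from $u_0$.
\item[(c)] For fixed $w$ and $T$, the law of $(u_t)_{t\le T}$ converges in total variation to the neutral law as $\epsilon\to0$, uniformly over $u_0$ with $A(u_0)\subset[-w,w]$.
\item[(d)] For the SPDE, and for the voter model, processes with ordered initial conditions can be coupled so that they remain ordered.
\end{enumerate}
\end{lem}

\begin{proof}
On the lattice these statements follow from the graphical construction, since the rates are bounded and updates occur only near active points.

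For the SPDE, the Markov property and the symmetries follow from uniqueness in law. For continuous $b$, (d) follows from the comparison theorem for Lipschitz coefficients \cite{Shi94} by approximation and uniqueness in law. In the same way, the solution is stochastically dominated by the one with drift $u(1-u)$. Stochastic order is preserved under weak limits. By the stability theorem of \cite{KT}, the drifts satisfying \eqref{small} which have these two properties form a class closed under pointwise limits. This class therefore contains all Borel drifts satisfying \eqref{small}.

The first claim in (a) follows from continuity of $u$. For the second, exchange the types if necessary so that $u_0\le H(\cdot-x)$, and compare with the drift $u(1-u)$. For that drift and initial condition $H$, the variable $\sup_{t\le T}R_t$ has a Gaussian tail \cite[Lemma 2.1]{MMR}.

Before contact, at most one piece takes a value in $(0,1)$ at any point, and the sum in (b) then takes that value. The drift and the noise variance vanish at $0$ and $1$, so both are additive over pieces. The sum thus solves the martingale problem for \eqref{spde} until contact. Continue it as a solution afterwards; uniqueness in law gives (b).

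Finally, when $A(u_0)$ is bounded, $\int_0^T\!\int u(1-u)$ is finite by (a), with or without drift. Dawson's Girsanov theorem then applies, as in \cite[Section 2.2]{MMR}. The neutral law $\Pm^0$ on $[0,T]$ has relative entropy
\begin{equation}\label{entropy}
\mathrm{Ent}(\Pm^0\,|\,\Pm)=\frac12\E^0\int_0^T\!\!\int\frac{b(u)^2}{u(1-u)}\,\rmd x\,\rmd t\le C(w,T)\epsilon^2.
\end{equation}
Pinsker's inequality gives (c).
\end{proof}

The next lemma bounds the density of the active set. Its first step follows the method of \cite[Section 3]{Tri}.

\begin{lem}\label{density}
There is $C_*$ such that for each $t\ge3$ and all models of sufficiently small size, depending on $t$,
\begin{equation}\label{dens}
\Pm(A_t\cap[x,x+1]\ne\emptyset)\le C_*t^{-1/2}\qquad\text{for all $u_0$ and $x$.}
\end{equation}
For the neutral SPDE with $\int u_0\le w$ and $t\ge3$, we also have
\begin{equation}\label{dens0}
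\Pm(A_t\ne\emptyset)\le Cwt^{-1/2},\qquad\Pm(A_t\cap[x,x+1]\ne\emptyset)\le Cwt^{-1}.
\end{equation}
\end{lem}

\begin{proof}
For the voter model, \eqref{dens} follows from duality with two coalescing walks. In a fixed space-time box, a perturbation can be coupled to agree with the voter model with probability tending to $1$ as $\epsilon\to0$, uniformly in $u_0$. This settles the lattice case.

For the SPDE, let $\varrho=1/\cosh$ and $S=\langle u_0,\varrho\rangle$. We claim that
\begin{equation}\label{locext}
\Pm(u_2\not\equiv0\text{ on }[-2,2])\le CS.
\end{equation}
Since $b(u)\le u$, we have $u_t\le e^tP_tu_0+N_t$, where $N$ is the stochastic convolution with kernel $e^{t-s}p_{t-s}$. In particular $\E u_t\le e^tP_tu_0$. On the box $[1,2]\times[-3,3]$ we have $P_tu_0\le CS$. For $z,z'$ in this box, the Burkholder and H\"older inequalities and the bound $u^6\le u$ give
\[
\E|N(z)|^{12}\le CS,\qquad\E|N(z)-N(z')|^{12}\le CS|z-z'|^{5/2}.
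\]
By Kolmogorov's criterion, $\E\sup|N|^{12}\le CS$ on the box. Hence $\chi=\inf\{t\ge1:\sup_{[-3,3]}u_t>1/2\}$ satisfies $\Pm(\chi\le2)\le CS$.

For $\delta>0$ put $D=\delta+2-t+(|x|-2)_+^2$ and $\psi_t=\beta e^{\beta(2-t)}\varrho/D$. If the absolute constant $\beta$ is large, then for $1\le t\le2$,
\[
\partial_t\psi+\tfrac12\psi''+\psi\le(-\beta+C+C/D)\psi\le\tfrac14\psi^2\Ind_{[-3,3]}.
\]
By It\^o's formula, $1-e^{-\langle u_t,\psi_t\rangle}$ is a supermartingale on $[1,2\wedge\chi]$. Its mean at time $1$ is at most $CS$. Letting $\delta\to0$ proves \eqref{locext}.

The same bound holds for $1-u$, and $\langle u_0,\varrho\rangle+\langle1-u_0,\varrho\rangle=\pi$. The Markov property therefore gives
\begin{equation}\label{twopoint}
\Pm(A_{t+2}\cap[x,x+1]\ne\emptyset)\le C\iint\varrho(y-x)\varrho(z-x)F_t(y,z)\,\rmd y\,\rmd z,
\end{equation}
where $F_t(y,z)=\E[u_t(y)(1-u_t(z))]$. Apply It\^o's formula to $s\mapsto P_{t-s}u_s(y)\,P_{t-s}(1-u_s)(z)$. It shows that $F$ is a bounded mild solution of $\partial_tF=\frac12\Delta F-\delta_0(y-z)F+e$, with $|e|\le\epsilon$. By the Feynman--Kac formula,
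\[
F_t(y,z)\le\E\big[u_0(B_t)e^{-\ell_t}\big]+\epsilon t,
\]
where $\ell$ is the intersection local time of independent Brownian motions $B$ and $B'$ started from $y$ and $z$. Since $\E e^{-\ell_t}\le C(1+|y-z|)t^{-1/2}$, this proves \eqref{dens}.

Now let $\epsilon=0$. For the first bound in \eqref{dens0}, sum \eqref{twopoint} over $x\in\Z$ and integrate over $y$ with $z-y$ fixed. For the second, use $\ell_t\ge\ell_{t/2}$ and $P_{t/2}u_0\le wt^{-1/2}$.
\end{proof}

We use two known results about the neutral models started from $H$.
\begin{enumerate}
\item[(N1)] The process $r^{-1}(L_{r^2t},R_{r^2t})$ converges in law, locally uniformly, to $(B_t,B_t)$. See \cite{Tri} for the SPDE and \cite{BMSV} for the voter model.
\item[(N2)] The widths $R_t-L_t$, $t\ge0$, are tight \cite{MT,CD}. The voter model is positive recurrent modulo translations \cite{CD}.
\end{enumerate}
Call an odd configuration \emph{narrow} if its active set has diameter at most $w_0$. On the lattice we take $w_0=0$. For the SPDE we take $w_0$ so large that the neutral process from $H$ is narrow at each time with probability at least $1/2$. In both cases this probability is bounded below uniformly in time.

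For an odd process let $\tau$ be the first time at which it is narrow. For an even process let $\tau$ be the first time at which it is constant. The \emph{collapse radius} is
\[
\rho=\sqrt\tau\vee\sup\{|x|:x\in A_t,\ t\le\tau\}.
\]
Throughout, $\gamma=9/10$.

\begin{defn}\label{brownian}
Let $\Pm^j$ be models and let $r_j\to\infty$. Initial conditions $u^j_0$ are \emph{thin} if $A(u^j_0)\subset[-\theta_jr_j,\theta_jr_j]$ with $\theta_j\to0$. The sequence $(\Pm^j,r_j)$ is \emph{Brownian} if there is $\sigma^2\in[1/2,2]$ such that for all thin initial conditions:
\begin{enumerate}
\item[(T1)] $\rho/r_j\to0$ in probability;
\item[(T2)] in the odd case, $r_j^{-1}(L_{r_j^2t},R_{r_j^2t})$ converges in law, locally uniformly, to $(\sigma B_t,\sigma B_t)$;
\item[(T3)] in the odd case, $\Pm^j(R_{r_j^2t}-L_{r_j^2t}\le r_j^\gamma)\to1$ for each $t>0$.
\end{enumerate}
\end{defn}

\begin{rmk}\label{sandwich}
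When Lemma \ref{structure}(d) applies, it suffices to check (T2) for $H$. Indeed, up to reflection, a thin odd process lies between two processes started from translates of $H$. Their limits are ordered and have the same law, so they coincide.
\end{rmk}

\begin{lem}\label{neutral}
The neutral model is Brownian along any sequence $r_j\to\infty$.
\end{lem}

\begin{proof}
Property (T2) follows from (N1) and Remark \ref{sandwich}.

A neutral process of initial mass $w$ survives to time $t$ with probability at most $Cwt^{-1/2}$. For the SPDE this is \eqref{dens0}. For the voter model the mass is a simple random walk whose jump rate is bounded below until extinction. Also, two ordered neutral processes can be coupled so that their difference is a neutral process. On the lattice this is the graphical coupling. For the SPDE it is given by the three-type stepping stone model $\partial_tv^i=\frac12\Delta v^i+\sum_{k\ne i}\sqrt{v^iv^k}\,\dot W^{ik}$, where $W^{ik}=-W^{ki}$.

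We may assume that $\theta_jr_j\to\infty$. Put $s=\theta_jr_j^2$. With probability tending to $1$, a thin even process is constant at time $s$, and a thin odd one agrees from time $s$ onwards with a process started from a single step. With (N2), this gives (T3).

It also shows that the widths at times $s,2s,\dots,ks$ are tight for each $k$. From a state of bounded width, the process is narrow a time $s$ later with probability bounded below, by the same coupling. Hence $\tau/s$ is tight. By comparison with steps and (N1), the edges advance by $o(r_j)$ in time $O(s)$. This proves (T1).
\end{proof}

\section{From one scale to the next}\label{sec:step}
Let $\Co_t$ be the set of positions of coalescing Brownian motions with variance parameter $\sigma^2\in[1/2,2]$, started from a finite set $S$. If $J$ is an interval and $S$ has diameter at most $w$, then
\begin{equation}\label{cbm}
\E|\Co_t\cap J|\le\frac{|J|}{\sigma\sqrt{\pi t}},\qquad\Pm(|\Co_t|\ge2)\le\frac{Cw}{\sqrt t},\qquad\Pm(|\Co_t|\ge3)\le\frac{Cw^3}{t^{3/2}}.
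\end{equation}
The first two bounds are standard; see \cite{SSS}. For the third we may assume $w\le\sqrt t$. Let $S=\{x_1<\dots<x_k\}$. If $|\Co_t|\ge3$, then for some $i$ no two of the paths from $x_i,x_{i+1},x_k$ have met. By the Karlin--McGregor formula \cite{KM}, this has probability at most $C(x_{i+1}-x_i)w^2t^{-3/2}$. Now sum over $i$.

Let $K$ be a large absolute integer, fixed in the proof of Proposition \ref{step}. A \emph{scale} is a power of $K$ larger than $d+1$. Fix an integer $C_1\ge\max(16,2C_*)$, and let $p$ be a negative power of $2$. The three statements in our induction concern edges, density and collapse.
\begin{description}
\item[$\hE(r)$:] If $R_0\le0$, then $\Pm(\sup_{t\le r^2}R_t>5r)\le1/2$.
\item[$\hD(r,p)$:] For every $u_0$, with probability at least $1-p$, the set $A_{r^2}\cap[-r/p^2,r/p^2]$ can be covered by $C_1p^{-3}$ intervals of length $r^\gamma$.
\item[$\hC(r)$:] If $A(u_0)\subset[-2r,2r]$, then $\Pm(\rho>Kr/2)\le K^{-\alpha}$, where $\alpha=5/2$ for odd $u_0$ and $\alpha=1/2$ for even $u_0$.
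\end{description}
By Lemma \ref{structure}(a) and the strong Markov property, $\hE(r)$ implies
\begin{equation}\label{edge}
\Pm\Big(\sup_{t\le r^2}R_t>R_0+6kr\Big)\le2^{-k},\qquad k\ge1,
\end{equation}
and likewise for the left edge.

For the rest of this section, $(\Pm^j,r_j)$ is a Brownian sequence. We write $r=r_j$ and $\hat A_t=r^{-1}A_{r^2t}$, and we measure space and time in these units unless a factor of $r$ is displayed. The notation $\hat A\subset S+o(1)$ means that $\hat A$ lies in the $\delta_j$-neighbourhood of $S$ for some $\delta_j\to0$.

\begin{lem}\label{finite}
Let $S$ be finite, let $\hat A_0\subset S+o(1)$, and fix $T>0$. The processes can be coupled with $\Co$, started from $S$, so that with probability tending to $1$:
\begin{enumerate}
\item[(a)] $\hat A_t\subset\Co_t+o(1)$ for all $t\le T$;
\item[(b)] at time $T$ the configuration is constant or consists of odd pieces of width at most $r^\gamma$, each within $o(1)$ of its own point of $\Co_T$.
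\end{enumerate}
\end{lem}

\begin{proof}
Cut the initial condition into one thin piece for each point of $S$. There are finitely many patterns of parities, so we may assume that the pattern does not depend on $j$. Let the pieces evolve independently. By (T1), the even pieces become constant in time $o(1)$, having moved by $o(1)$. By (T2) and Skorokhod's representation, we may assume that the edges of the odd pieces converge uniformly on $[0,T+1]$ to independent Brownian motions.

When two odd pieces come into contact, join them into one even piece and give it a fresh independent evolution. The other pieces keep their evolutions. By Lemma \ref{structure}(b) and the strong Markov property, this constructs the process correctly as long as no other kind of contact occurs.

Almost surely, the first meeting times of the pairs of limiting Brownian motions are distinct and differ from $T$, no third path is present at such a meeting, and the two paths cross immediately afterwards. Consider the meetings of surviving paths in order. At each one the contact time converges to the meeting time, and the joined piece is thin. By (T1) it becomes constant in time $o(1)$ and within distance $o(1)$, before any other piece comes near. Thus, with probability tending to $1$, no other contact occurs, and the surviving odd pieces follow annihilating Brownian motions. By (T3) their widths at time $T$ are at most $r^\gamma$.

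Finally, give each point of $S$ the parity of its piece, and add parities when paths of $\Co$ merge. The odd paths are annihilating Brownian motions. We can therefore realise the annihilating system as a subsystem of $\Co$.
\end{proof}

An arbitrary configuration will be known to be sparse only in a window. The next lemma shows that gaps in the window screen its centre from whatever lies outside. Put
\[
\Lambda=4Kp^{-2},\qquad m=8KC_1p^{-3}.
\]

\begin{lem}\label{screen}
There is $p_0=p_0(K,C_1)$ such that the following holds for $p\le p_0$ and $1\le T\le2K^2$. Assume that the $r_j$ are scales, and that for each fixed $k\ge0$, $\hE(K^{-k}r_j)$ holds for $\Pm^j$ when $j$ is large. Let $|S|\le m$ and
\[
\hat A_0\cap[-2\Lambda,2\Lambda]\subset S+o(1).
\]
Then there are couplings with $\Co$ such that, with probability at least $1-p/8-o(1)$, conclusions (a) and (b) of Lemma \ref{finite} hold for the part of the configuration in $[-\Lambda,\Lambda]$. On this event, if $\hat A_0$ and $(\Co_t)_{t\le T}$ lie to the left of $\Lambda$, then (a) holds on $[-\Lambda,\infty)$.
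\end{lem}

\begin{proof}
Let $g=\Lambda/(8m)=p/(16C_1)$, and divide $[0,T]$ into $m$ equal steps. At the start of step $i$ we shall have an interval $J_i$, and a subset $S_i$ of the current positions of $\Co$, such that $\hat A\cap J_i\subset S_i+o(1)$. We begin with $J_0=[-2\Lambda,2\Lambda]$ and $S_0=S$.

Starting from the right end of $J_i$, lay down consecutive open cells of length $4g$ until one contains no point of $S_i$. Do the same from the left end. Let $J_{i+1}$ be the interval between the midpoints of the two empty cells, and discard the points of $S_i$ outside it. Every other cell laid down contains a discarded point. There are $m$ steps, and at most $m$ points are ever discarded. Hence each end moves by less than $4g\cdot2m=\Lambda$ in total, and every $J_i$ contains $[-\Lambda,\Lambda]$ in its interior.

Cut the configuration at the ends of $J_{i+1}$, and let the three pieces evolve independently for time $T/m$. Each of the four edges facing a cut starts at distance at least $2g-o(1)$ from it. Call the step successful if none of them advances by more than $g$. In that case there is no contact, and the process agrees with the middle piece on $J_{i+1}$ throughout the step.

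Lemma \ref{finite} couples the middle piece with the paths of $\Co$ from the retained points. Let $S_{i+1}$ be their positions at the end of the step. That lemma holds for every deterministic sequence of initial conditions, and the law of the retained set does not depend on $j$. It may therefore be applied conditionally on the past in each of the finitely many steps.

Since $T/m\le Kp^3$, a step lasts at most $(r')^2$ in the original units, for a scale $r'=K^{-k}r\le(Kp)^{3/2}r$ with $k$ fixed. By \eqref{edge} at scale $r'$, the probability that some step is unsuccessful is at most
\[
4m\,2^{-\lfloor cp^{-1/2}\rfloor},\qquad c=(96C_1K^{3/2})^{-1}.
\]
This is below $p/8$ for all small $p$. In the situation of the last assertion, the right-hand piece is constant at every step.
\end{proof}

We decrease $p_0$, keeping it a power of $2$, so that $p_0\le K^{-4}$ and $(8Kp)^2\le p/8$ for $p\le p_0$.

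\begin{prop}\label{step}
Let $(\Pm^j,r_j)$ be Brownian, where the $r_j$ are scales, and let $p\le p_0$. Suppose that $\hD(r_j,p)$, and $\hE(K^{-k}r_j)$ for each fixed $k\ge0$, hold for $\Pm^j$ when $j$ is large. Then so do
\[
\hE(Kr_j),\qquad\hD(Kr_j,p),\qquad\hD(Kr_j,p/2),\qquad\hC(Kr_j).
\]
\end{prop}

\begin{proof}
Call $u$ \emph{sparse} if $A(u)\cap[-2\Lambda r,2\Lambda r]$ can be covered by $m$ intervals of length $r^\gamma$. This window is a union of $8K$ translates of the one in $\hD(r,p)$. Hence, for every $u_0$,
\begin{equation}\label{sparse}
\Pm^j(u_{r^2}\text{ is not sparse})\le8Kp.
\end{equation}
Any sequence of sparse configurations has a subsequence along which the rescaled covering intervals converge to a set $S$ with $|S|\le m$. The bounds which we now draw from Lemmas \ref{finite} and \ref{screen} therefore hold uniformly over sparse configurations, up to an error $o(1)$.

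\smallskip
\emph{Density.} Let $q\in\{p,p/2\}$. By \eqref{sparse} and the Markov property, the process is sparse at time $1$ or at time $2$, except with probability $(8Kp)^2\le q/4$. From the first such time apply Lemma \ref{screen}, with $T=K^2-1$ or $T=K^2-2$ respectively. It fails with probability at most $q/4+o(1)$.

Otherwise, since $K/q^2\le\Lambda$, the number of intervals needed in $\hD(Kr,q)$ is at most the number of points of $\Co_T$ within distance $K/q^2+1$ of the origin. By \eqref{cbm} this number has mean at most $4q^{-2}$. It exceeds $C_1q^{-3}$ with probability at most $q/4$. The total probability of failure is at most $3q/4+o(1)$.

\smallskip
\emph{Edges.} Let $R_0\le0$. By \eqref{edge} and \eqref{sparse}, except with probability $1/8+8Kp$, the right edge stays below $18$ until time $1$, and the process is then sparse. Apply Lemma \ref{screen} with $S\subset(-\infty,18]$ and $T=K^2$. The rightmost path of $\Co$ is a Brownian motion, and it exceeds $18+4K$ before time $T$ with probability less than $1/100$. For large $K$ we have $18+4K<5K\le\Lambda$. Thus
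\[
\Pm^j\Big(\sup_{t\le K^2r^2}R_t>5Kr\Big)\le\frac18+8Kp+\frac p8+\frac1{100}+o(1)<\frac12.
\]

\smallskip
\emph{Collapse.} Let $\hat A_0\subset[-2K,2K]$. Except with probability $2\cdot2^{-\lfloor K/6\rfloor}+8K^{-3}$, the process is sparse at time $1$ and $\hat A_1\subset[-3K,3K]$. The whole active set then lies in the window, so Lemma \ref{finite} applies. Take $T=K^{3.9}$. By \eqref{cbm},
\[
\Pm(|\Co_T|\ge2)\le CK^{-0.95},\qquad\Pm(|\Co_T|\ge3)\le CK^{-2.85}.
\]
Also, $\Co$ leaves $[-K^2/4,K^2/4]$ before time $T$ with probability at most $C\exp(-K^{0.1}/C)$.

The number of odd pieces in Lemma \ref{finite}(b) is at most $|\Co_T|$ and has the parity of $u_0$. If $u_0$ is even and $|\Co_T|\le1$, there are none, and the configuration is constant. If $u_0$ is odd and $|\Co_T|\le2$, there is exactly one. By (T1) it becomes narrow after a further time $o(1)$ and within distance $o(1)$. In either case, if $\Co$ has stayed in $[-K^2/4,K^2/4]$ and $K$ is large, then $\rho\le K^2r/2$.

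The probability of failure is therefore at most $CK^{-0.95}+o(1)$ in the even case and $CK^{-2.85}+o(1)$ in the odd case. The constant $C$ is absolute. We fix $K$ so large that $CK^{-0.35}\le1/2$, and $\hC(Kr)$ follows.
\end{proof}

\section{Proof of Theorem \ref{main} for balanced drifts, and of Theorem \ref{lattice}}\label{sec:balanced}
In this section all drifts are balanced. Call a scale $r$ \emph{good} for a model if $\hE(r)$, $\hD(r,p_0)$ and $\hC(r)$ hold. We first start the induction.

\begin{lem}\label{base}
There is a scale $r_0$ such that each scale $r\ge r_0$ is good for all models of sufficiently small size, depending on $r$.
\end{lem}

\begin{proof}
Statement $\hD(r,p_0)$ follows from \eqref{dens} and Markov's inequality, since $C_1\ge2C_*$.

For the neutral model, the probability in $\hE(r)$ is at most $1/4$ when $r$ is large, by comparison with a step and (N1). For the SPDE with drift, comparison again reduces $\hE(r)$ to a step initial condition, and Lemma \ref{structure}(c) applies. On the lattice the event in $\hE(r)$ is determined by a bounded space-time box, so the coupling in the proof of Lemma \ref{density} applies. Thus there is $r_*$ such that for each $r\ge r_*$, both $\hE(r)$ and $\hD(r,p_0)$ hold for all sufficiently small models.

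Suppose that along some scales $r_j\to\infty$, the statement $\hC(Kr_j)$ fails for arbitrarily small models. Choose such a model $\Pm^j$, small enough for two things. First, $\hE$ and $\hD$ hold at all scales in $[r_*,r_j]$. Second, whenever $A(u_0)\subset[-r_j,r_j]$, its law up to time $r_j^3$ is within $1/j$ of the neutral law in total variation. By Lemma \ref{neutral}, $(\Pm^j,r_j)$ is Brownian. This contradicts Proposition \ref{step}.
\end{proof}

The collapse estimates at successive scales multiply.

\begin{lem}\label{tail}
Suppose that $\hC$ holds at all scales in $[r_0,r]$. If $r_0\le w\le y\le r$ and $A(u_0)\subset[-w,w]$, then $\Pm(\rho>y)\le K^5(w/y)^\alpha$.
\end{lem}

\begin{proof}
For a scale $s\ge w$, let $\chi_s$ be the minimum of $s^2$ and the first time that $A_t\not\subset[-s,s]$. At that time the active set lies in $[-2s,2s]$. Let $G_s$ be the event that the process restarted at $\chi_s$ has collapse radius greater than $Ks/2$. Then $G_s\in\F_{\chi_{Ks}}$, and $\Pm(G_s\mid\F_{\chi_s})\le K^{-\alpha}$ for $s\le r$. If $G_s$ fails, then $\rho\le Ks$. So $\rho>y$ requires $G_s$ for every scale $s$ in $[w,y/K]$, and there are at least $\log_K(y/w)-2$ of these.
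\end{proof}

We next show that collapse at small scales gives Brownian motion at large scales. This is where we use that $5/2>2$, and that interfaces have no net drift.

\begin{prop}\label{clt}
There is $\epsilon_1>0$ with the following property. Let $\Pm^j$ be models of size at most $\epsilon_1$ and let $r_j\to\infty$. If $\hC$ holds for $\Pm^j$ at all scales in $[r_0,r_j]$, then $(\Pm^j,r_j)$ has a Brownian subsequence.
\end{prop}

\begin{proof}
Write $r=r_j$. Lemma \ref{tail} gives (T1). For (T2) and (T3) we may therefore start from a narrow configuration with $R_0=0$. By reflection we may assume that it equals $1$ near $-\infty$.

Put $t_*=10^4(w_0+1)^2$ and $\tau_0=0$. Let $\tau_{k+1}$ be the first time $t\ge\tau_k+t_*$ at which the process is narrow, and let $X_k=R_{\tau_k}$. We call $[\tau_k,\tau_{k+1}]$ a \emph{cycle}. Let $\rho_k$ be the larger of $\sqrt{\tau_{k+1}-\tau_k}$ and the greatest distance from $X_k$ reached by the active set during the cycle. Lemmas \ref{structure}(a) and \ref{tail} give
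\begin{equation}\label{cycle}
\Pm^j(\rho_k>y\mid\F_{\tau_k})\le Cy^{-5/2},\qquad y\le r,
\end{equation}
on $\{\tau_k<\infty\}$, where $C$ does not depend on $j$ or $\epsilon_1$. By Lemma \ref{base}, the neutral model satisfies this for all $y$.

Call a cycle \emph{short} if $\rho_k\le r^\gamma/2$. At most $Tr^2+1$ cycles begin by time $Tr^2$. They are all short, except with probability $O(r^{2-5\gamma/2})=O(r^{-1/4})$. This proves (T3), and shows that both edges stay within $r^\gamma$ of the current $X_k$.

For narrow $u$ define
\[
v_1(u)=\E^j_u[(X_1-X_0)^2;\ \rho_0\le r^\gamma/2],\qquad v_2(u)=\E^j_u[\tau_1;\ \rho_0\le r^\gamma/2].
\]
Let $v_1^0$ and $v_2^0$ be the neutral expectations without truncation. By \eqref{cycle}, the event $\{\rho_0>y\}$ contributes at most $Cy^{-1/2}$ to each of the four. On its complement we use Lemma \ref{structure}(c). Choosing first $y$ and then $\epsilon_1$, we obtain for large $j$
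\begin{equation}\label{close}
|v_i(u)-v^0_i(u)|\le1\qquad\text{for }i=1,2\text{ and all narrow }u.
\end{equation}

\smallskip
\emph{The lattice.} A narrow configuration is a single step, so the cycles are independent and identically distributed. The increment $X_1-X_0$, restricted to a short cycle, is symmetric, because reflection combined with exchange of types preserves $H$. By \eqref{cycle}, the truncated squared increments and durations are uniformly integrable. Donsker's theorem for triangular arrays and the weak law of large numbers give (T2), with $\sigma^2=\lim v_1/v_2$, along any subsequence on which $v_1$ and $v_2$ converge. Applied to the neutral model and compared with (N1), the same argument gives $v_1^0=v_2^0\ge t_*$. By \eqref{close}, $\sigma^2\in[1/2,2]$.

\smallskip
\emph{The SPDE.} By Remark \ref{sandwich}, we need only prove (T2) for the initial condition $H$.

We first compare $v_1^0$ and $v_2^0$. Let $q(u)=\int2x(u-H)(x)\,\rmd x$. In the neutral model $q(u_t)-t$ is a martingale, and \eqref{cycle} justifies stopping it at $\tau_1$. A narrow $u$ with right edge $X$ has $|q(u)-X^2|\le2w_0(|X|+w_0)$. Hence $|v_1^0-v_2^0|\le2w_0(v_1^0)^{1/2}+4w_0^2$, and so
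\begin{equation}\label{ratio}
\big|(v_1^0)^{1/2}-(v_2^0)^{1/2}\big|\le4w_0,\qquad v_2^0\ge t_*.
\end{equation}

Next we construct a martingale which stays close to the interface. Let $Q_t$ be the semigroup of $\Pm^j$, and put $\Theta=r^6$. As the drift is balanced, some convex combination $c(u)$ of the two edges of $u$ satisfies $Q_\Theta c(H)=0$. The function $c$ is increasing in $u$, and $u$ lies between the translates of $H$ to its two edges. By Lemma \ref{structure}(d), $Q_sc(u)-Q_sc(H)$ lies between the edges of $u$ for every $s$. The same is true of
\[
h(u)=\frac1\Theta\int_0^\Theta\big(Q_sc(u)-Q_sc(H)\big)\rmd s.
\]
In particular, $|Q_\Theta c(u)-c(u)|$ is at most the width of $u$. The strong Markov property shows that
\[
M_t=h(u_t)-\frac1\Theta\int_0^t(Q_\Theta c-c)(u_s)\,\rmd s
\]
is a martingale along bounded stopping times.

Let $\zeta$ be the first time at which the current cycle violates the bound on the duration or range of a short cycle. Put $\tau_k'=\tau_k\wedge\zeta$ and $\xi_k=M_{\tau'_{k+1}}-M_{\tau'_k}$. For $k\le r^3$, the process $M$ stays within distance $1$ of $[L_t,R_t]$ up to time $\tau_k'$. Thus
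\[
|\xi_k|\le(\rho_k\wedge r^\gamma)+w_0+2,\qquad\text{and}\qquad|\xi_k-(X_{k+1}-X_k)|\le2w_0+2\ \text{ if }\tau_{k+1}\le\zeta.
\]
By \eqref{cycle}, \eqref{close}, \eqref{ratio} and the choice of $t_*$, for large $j$ we have
\[
\E|\xi_k|^{9/4}\le C,\qquad\tfrac12\E[\tau'_{k+1}-\tau'_k\mid\F_{\tau_k}]\le\E[\xi_k^2\mid\F_{\tau_k}]\le2\E[\tau'_{k+1}-\tau'_k\mid\F_{\tau_k}].
\]

Burkholder's inequality gives $\E|M_{\tau'_k}-M_{\tau'_l}|^{9/4}\le C|k-l|^{9/8}$. Let $k(t)=\min\{k:\tau_k\ge tr^2\}$. Then $k(t)-k(s)\le(t-s)r^2+1$ for $s<t$, and $\E\tau'_{k(t)}=(t+o(1))r^2$. It follows that the processes $r^{-1}M_{\tau'_{k(t)}}$ are tight with continuous limits, and that their squares are uniformly integrable. Along a subsequence, both rescaled edges therefore converge to one continuous process $Y$, with $\E Y_t=0$ and $t/2\le\E Y_t^2\le2t$.

Given $\F_{tr^2}$, the variable $R_{(t+s)r^2}$ lies stochastically between $L_{tr^2}+R'$ and $R_{tr^2}+R'$, where $R'$ is an independent copy of $R_{sr^2}$. These bounds differ by $o(r)$ in probability. So $Y$ has independent stationary increments. Being continuous and centred, it is a Brownian motion, with $\sigma^2\in[1/2,2]$.
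\end{proof}

\begin{prop}\label{all}
There is $\epsilon_0\in(0,\epsilon_1]$ such that every scale $r\ge r_0$ is good for every model of size at most $\epsilon_0$.
\end{prop}

\begin{proof}
Otherwise there are models $\Pm^j$, with sizes tending to $0$, each having a first scale $Kr_j\ge r_0$ which is not good. Lemma \ref{base} shows that $r_j\to\infty$. By Proposition \ref{clt}, a subsequence is Brownian. Along it, Proposition \ref{step} shows that $Kr_j$ is eventually good. This is a contradiction.
\end{proof}

From now on we fix a model of size at most $\epsilon_0$. Lemma \ref{tail} and \eqref{cycle} then hold for all $y$, and every sequence $r_j\to\infty$ has a Brownian subsequence.

\subsection*{Clustering and extinction}
Lemma \ref{tail} shows that $\rho<\infty$ almost surely, which proves (ii).

If $\hD(r,p)$ holds at all large scales, then so does $\hD(r,p/2)$, by Proposition \ref{step} applied along subsequences. Hence for every $p\le p_0$, $\hD(r,p)$ holds at all large scales.

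Take any $t_j\to\infty$, any $a_j=o(\sqrt{t_j})$ and any initial conditions. Choose scales $r_j$ with $2\le t_j/r_j^2\le2K^2$, and pass to a Brownian subsequence. Use \eqref{sparse} at time $r_j^2$, and then Lemma \ref{screen} with $T=2K^2$. By \eqref{cbm}, the probability that $\Co_s$ meets a given interval of length $o(1)$ is $o(1)$, uniformly in $s\ge1$. Therefore
\[
\limsup_j\Pm\big(A_{t_j}\cap[-a_j,a_j]\ne\emptyset\big)\le8Kp+p/8.
\]
Letting $p\to0$ proves \eqref{cluster} and (i).

\subsection*{The interface}
An odd process becomes narrow in finite time, so for tightness we may start from a narrow state. At most one cycle begins in each time interval $(t-i-1,t-i]$. If that cycle covers time $t$ and $R_t-L_t>2y$, then its $\rho_k$ is at least $y\vee\sqrt i$. By \eqref{cycle},
\[
\Pm(R_t-L_t>2y)\le C\sum_{i\ge0}(y\vee\sqrt i)^{-5/2}\le Cy^{-1/2},\qquad y\ge1.
\]
This proves tightness. Property (T2) gives the invariance principle along subsequences, so it remains to show that $\sigma$ does not depend on the subsequence. On the lattice, $\sigma^2=\E(X_1-X_0)^2/\E\tau_1$.

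For the SPDE, start from $H$ and let $t\ge1$. By \eqref{cycle}, $\Pm(R_t-L_t>y)\le Cty^{-5/2}$, and hence $\|R_t-L_t\|_2\le Ct^{2/5}$. By comparison, $R_{kt}$ lies stochastically between a sum of $k$ independent copies of $L_t$ and a sum of $k$ independent copies of $R_t$. Under the quantile coupling it is therefore within $Ckt^{2/5}$ of the latter sum in $L^2$. So $f(t)=(\mathrm{Var}(R_t)/t)^{1/2}$ satisfies
\[
|f(kt)-f(t)|\le C\sqrt k\,t^{-1/10}.
\]
It follows that $f_\infty(t)=\lim_if(2^it)$ exists, that $|f(t)-f_\infty(t)|\le Ct^{-1/10}$, and that $f_\infty(k)=f_\infty(1)$ for every integer $k\ge1$. Thus $f$ converges along the integers. By \eqref{edge}, the variables $R_t^2/t$ are uniformly integrable, so every subsequential $\sigma$ equals $f_\infty(1)$.

This proves (iii), and completes the proofs of Theorem \ref{lattice} and of the balanced case of Theorem \ref{main}.\qed

\section{Proof of Theorem \ref{main} for unbalanced drifts}\label{sec:unbalanced}
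After exchanging the types and reflecting if necessary, we may assume that $\E_H[R_{t_0}]<0$ for some $t_0$. Let $G$ be the event that, on each compact set, $u_t$ vanishes for all large $t$.

Start from $H$. By comparison, the increments of $(R_{kt_0})_{k\ge0}$ are conditionally dominated by the law of $R_{t_0}$. The strong law of large numbers and Lemma \ref{structure}(a) give $\limsup_tR_t/t<0$ almost surely. Choose $a_0$ with $\Pm_H(\sup_tR_t<a_0-d)\ge3/4$.

Suppose that $u_0=0$ on $[-a_0,a_0]$, and cut it at the origin. Each piece lies below a step. With probability at least $1/2$, the two pieces never come into contact and recede to infinity. By Lemma \ref{structure}(b), $\Pm_{u_0}(G)\ge1/2$.

We claim that for all $w,\delta>0$ there is $c(w,\delta)>0$ such that
\begin{equation}\label{irreducible}
\int_{-w}^w(1-u_0)\,\rmd x\ge\delta\quad\Longrightarrow\quad\Pm_{u_0}(G)\ge c(w,\delta).
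\end{equation}
By comparison we may set $u_0=1$ outside $[-w,w]$. Let $\Omega_t$ be the event that $u_t=0$ on $[-a_0,a_0]$. For the neutral equation, \eqref{dens0} applied to $1-u$ gives
\[
\Pm^0(\Omega_t)\ge\E^0[1-u_t(0)]-\Pm^0(A_t\cap[-a_0,a_0]\ne\emptyset)\ge\delta p_t(w)-\frac{C(a_0+1)w}t.
\]
Fix $t$ so large that the right-hand side is positive. The entropy inequality
\[
\Pm^0(\Omega_t)\log\frac1{\Pm(\Omega_t)}\le\mathrm{Ent}(\Pm^0\,|\,\Pm)+\log2
\]
and \eqref{entropy} now bound $\Pm(\Omega_t)$ from below, uniformly in $u_0$. Since $\Pm(G)\ge\Pm(\Omega_t)/2$, this proves \eqref{irreducible}.

Now let $u_0$ be arbitrary. By L\'evy's zero--one law, $\Pm(G\mid\F_t)\to0$ almost surely on $G^c$. By \eqref{irreducible}, $u_t\to1$ locally in $L^1$ on that event. On $G$ we have $u_t\to0$ locally. In both cases the product $\langle u_t,\varrho(\cdot-x)\rangle\langle1-u_t,\varrho(\cdot-x)\rangle$ tends to $0$. By bounded convergence, the right-hand side of \eqref{twopoint} tends to $0$ for every $x$, and \eqref{cluster} follows.

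Finally, for any drift covered by the theorem, integrate \eqref{cluster} against a stationary law. That law must be concentrated on the two constant functions $0$ and $1$.\qed

\end{document}
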